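# SLOPE beyond orthogonality—exact false discovery rate control under Gaussian designs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bogdan, van den Berg, Sabatti, Su and Candès proved that SLOPE with Benjamini–Hochberg (BH) weights has false discovery rate (FDR) at most $qp_0/p$ under orthogonal designs, and asked for weights that provably work under Gaussian designs. We answer this for the square-root form of the program,
$$\min_{b\in\mathbb R^p}\ \sqrt n\,\|y-Xb\|+\lambda_1|b|_{(1)}+\dots+\lambda_p|b|_{(p)}.$$
If $2\phi(\lambda_i)/\lambda_i=q\min(i,n-2)/p$, where $\phi$ is the normal density, then $\mathrm{FDR}\le qp_0/p$ for every $n\ge3$, every $p$, every coefficient vector and every unknown noise level. A companion bound covers sign errors, and a randomized reduction covers any known design covariance. We also settle the status of the BH weights themselves. Their FDR exceeds $qp_0/p$ by a factor of at most $1+O(n^{-1/2}\log\log n)$, uniformly in $p$, the signal and $q\le 1/2$. Yet it can be strictly larger than $q$, so some correction is necessary.

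## Introduction

Penalized regression is often used to decide which of many variables affect a response. The resulting list is most useful when it comes with an error guarantee that holds at the sample size at hand, under assumptions that can be checked.

Think of a screening experiment in which $p$ compounds are combined at independently randomized levels in $n$ assays, with $n$ far below $p$. The experimenter knows the distribution of the design, having chosen it. She does not know the noise level, how many compounds are active, or how strongly. A guarantee that requires a few strong effects is of little use to her, and an orthogonal design is impossible.

We model this by $y=X\beta+z$, with $z\sim\mathcal N(0,\sigma^2I_n)$ independent of $X$ and $\sigma>0$. Given an estimate $\hat b$, let $R$ be the size of its support and $V$ the number of selected variables with $\beta_j=0$. Then $\mathrm{FDR}=\mathbb E[V/(R\vee1)]$, with the expectation over $X$ and $z$. The number of zero coefficients is $p_0$. Our aim is a single convex program whose support satisfies $\mathrm{FDR}\le qp_0/p$ whatever $\beta$ may be.

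Section 1 states the main theorem and relates it to earlier work. Section 2 treats the BH weights and correlated designs. Section 3 lists open questions. The proofs are in the Appendix.

## 1. Square-root SLOPE

### 1.1. From orthogonal to Gaussian designs

For $\lambda_1\ge\dots\ge\lambda_p>0$ let $J(b)=\sum_i\lambda_i|b|_{(i)}$, where $|b|_{(1)}\ge\dots\ge|b|_{(p)}$. SLOPE solves
$$\min_b\ \tfrac12\|y-Xb\|^2+\sigma J(b).\tag{1.1}$$
Write $\bar\Phi$ for the normal upper tail and define the BH weights by $2\bar\Phi(\lambda_{\rm BH}(i))=qi/p$. Theorem 1.1 of Bogdan et al. (2015) says that (1.1) with these weights has $\mathrm{FDR}\le qp_0/p$ when $X'X=I$ and $\sigma$ is known.

A *Gaussian design* has independent $\mathcal N(0,1/n)$ entries. Here the scale of the penalty has to come from the data.

**Proposition 1.1.** *Fix $n$ and $\sigma$, and for each $p$ choose any deterministic weights. Under a Gaussian design, (1.1) satisfies $\sup_\beta\mathrm{FDR}\to1$ as $p\to\infty$.*

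We therefore use the square-root program of Stucky and van de Geer (2017),
$$\min_b\ \sqrt n\,\|y-Xb\|+J(b).\tag{1.2}$$
A solution with nonzero residual solves (1.1) with $\sigma$ replaced by $\|y-X\hat b\|/\sqrt n$. Throughout, $\hat b$ is any measurable solution of (1.2), and $m=\min(p,n-2)$.

**Theorem 1.2.** *Consider a Gaussian design with $n\ge3$ and $p\ge1$. For $q\in(0,1)$ define the weights by*
$$\frac{2\phi(\lambda_i)}{\lambda_i}=\frac{q\,(i\wedge m)}{p}.\tag{1.3}$$
*Then for every $\beta\in\mathbb R^p$ and $\sigma>0$,*
$$\mathrm{FDR}\le q\,\frac{p_0}{p}.$$
*Moreover, if $V_\pm$ counts the selected variables with $\operatorname{sign}\hat b_j\ne\operatorname{sign}\beta_j$, then*
$$\mathbb E\Big[\frac{V_\pm}{R\vee1}\,;\ R\le n-3\Big]\le q\,\frac{p+p_0}{2p}.$$

Three remarks are in order.

1. The weights are very close to the BH weights. The classical inequalities
$$\bar\Phi(t)<\phi(t)/t\le(1+t^{-2})\bar\Phi(t)\tag{1.4}$$
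and the fact that $e^{t^2/2}\bar\Phi(t)$ decreases give $0<\lambda_i-\lambda_{\rm BH}(i)\le\lambda_{\rm BH}(i)^{-3}$ for $i\le m$. For $p=5000$ and $q=0.1$, the first weight is $4.276$ instead of $4.265$.
2. There is no remainder term, and no condition on sparsity, signal strength or $p/n$.
3. The second bound is informative even if no coefficient vanishes. It controls the directional FDR of the rule that reports the signs of $\hat b$ unless $n-2$ or more variables are selected.

### 1.2. Relationship to earlier work

Bogdan et al. (2015) observed that SLOPE with BH weights loses FDR control under Gaussian designs. They proposed a heuristic adjustment, and listed both provably valid weights and data-driven tuning as open problems.

The later guarantees are asymptotic. Su and Candès (2016) bound the number of false selections while proving minimaxity. Closest to our setting, Kos and Bogdan (2020) show that $\mathrm{FDR}\to0$ for weights $(1+\delta)\lambda_{\rm BH}$. They assume that the sparsity $k$ satisfies $k/p\to0$ and $k^2\log p/n\to0$, and that every signal is at least $2\sigma(1+\delta)\sqrt{2\log p}$. Hejný, Wallin and Bogdan (2023) obtain the level $qp_0/p$ for fixed $p$ as $n\to\infty$. Hu and Lu (2019) and Bu et al. (2021) compute limiting error rates when $n$, $p$ and $k$ are proportional. The work of Stucky and van de Geer (2017) and Derumigny (2018) on (1.2) concerns estimation. Model-X knockoffs [Candès et al. (2018)] give finite-sample control by a different route, using synthetic variables and a separate filter.

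Our proof borrows several ideas. The count $\tilde R$ below comes from the orthogonal proof in Bogdan et al. (2013). Working with the joint density of an estimate and its subgradient follows Zhou (2014) and Tian Harris et al. (2016). The link between Gaussian designs and a normal means problem is familiar from the convex Gaussian min-max theorem [Thrampoulidis, Oymak and Hassibi (2015)], although we need identities instead of comparisons.

The main difficulty is absent from the orthogonal case. There, once a null variable is selected, its value has no further effect on $R$. Here a selected null adds noise to the fit and can push other variables out of the model. We show that replacing $\bar\Phi(t)$ by $\phi(t)/t$ pays for this effect.

## 2. Further results

### 2.1. The Benjamini–Hochberg weights

**Theorem 2.1.** *In the setting of Theorem 1.2, take instead $\lambda_i=\lambda_{\rm BH}(i\wedge m)$. Then for all $\beta$ and $\sigma>0$,*
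$$\mathrm{FDR}\le(1+\varepsilon)\,q\,\frac{p_0}{p},\qquad \varepsilon=3\sum_{r=1}^{m-1}\frac{\lambda_r^{-2}+\lambda_r^{-4}}{(r+1)\sqrt{n-r-1}}.$$
*For $q\le1/2$, we have $\varepsilon\le Cn^{-1/2}\log\log n$ with an absolute constant $C$.*

The number $\varepsilon$ is computable and nondecreasing in $q$. Using these weights at level $q/(1+\varepsilon)$ is thus a second way to obtain $\mathrm{FDR}\le qp_0/p$. Its cost vanishes as $n\to\infty$, however large $p$ is.

### 2.2. A correction is necessary

One would most like Theorem 2.1 to hold with $\varepsilon=0$. This is false, even with $q$ in place of $qp_0/p$.

**Theorem 2.2.** *There are $n,p,q,\beta,\sigma$, with $n$ arbitrarily large, for which (1.2) under a Gaussian design has $\mathrm{FDR}>q$. This holds both for $\lambda_i=\lambda_{\rm BH}(i)$ and for $\lambda_i=\lambda_{\rm BH}(i\wedge m)$.*

### 2.3. Correlated designs

Let the rows of $X$ be independent $\mathcal N(0,\Sigma/n)$ with $\Sigma\succ0$ known. Choose a diagonal $\Delta\succ0$ with $\Delta^2\preceq\Sigma$. In the spirit of Gaussian knockoffs, set $\tilde X=X\Sigma^{-1}\Delta+E$, where $E$ is drawn independently with i.i.d. rows $\mathcal N(0,(I-\Delta\Sigma^{-1}\Delta)/n)$.

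**Corollary 2.3.** *Theorems 1.2 and 2.1 hold for (1.2) applied to $(y,\tilde X)$.*

Indeed, computing covariances shows that $\tilde X$ is a Gaussian design independent of $W=X-\tilde X\Delta$. Hence $y=\tilde X(\Delta\beta)+(W\beta+z)$ is an instance of our model with the same signs and a larger unknown noise level. In a factor model where $\Sigma-\Delta^2$ has rank $f\le n-3$, projecting out the columns of $W$ and rescaling removes the extra noise at a cost of $f$ observations.

## 3. Discussion

The orthogonal FDR bound survives under Gaussian designs, with unknown noise and arbitrary signals, after a small correction that cannot be dropped. Several questions remain.

First, the smallest valid correction is unknown. Our counterexample uses a small $q$ and exhibits a relative excess of order $n^{-3/2}$ up to logarithms, well below the bound of Theorem 2.1.

Second, the proof uses Gaussianity of both design and noise, and the bound on sign errors excludes saturated fits. We do not know whether these restrictions are needed.

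Third, we make no claim about power. In particular, the reduction of Section 2.3 may be wasteful for ill-conditioned $\Sigma$.

## Appendix A. Preliminaries

In Appendices A–C and in the proof of Theorem 2.2, we multiply $X$ and $y$ by $\sqrt n$ and rename $\sigma$. Thus $X$ has standard normal entries and the objective is $\|y-Xb\|+J(b)$. In Appendices A and B the weights are arbitrary. We write $\phi$ for the standard normal density in any dimension.

### A.1. Geometry

Let $\Lambda_r=\lambda_1+\dots+\lambda_r$. The norm $J$ is the support function of
$$\mathcal C=\Big\{v:\ \sum_{i\in A}|v_i|\le\Lambda_{|A|}\text{ for all }A\Big\}.$$
The dual program maximizes $\langle y,u\rangle$ subject to $\|u\|\le1$ and $X'u\in\mathcal C$. Let $\hat u$ be a measurable dual solution and $\hat v=X'\hat u$. Then $(\hat b,\hat v)$ belongs to $\Gamma=\{(b,v):v\in\partial J(b)\}$, and $\hat u$ is the normalized residual whenever the residual is nonzero.

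Call $A$ *tight* for $v$ if its constraint holds with equality. Tight sets are closed under unions and intersections, since $\Lambda$ is concave. If $(b,v)\in\Gamma$ and $b$ has $R$ nonzero entries, its support is tight and
$$v_i\operatorname{sign}(b_i)\ge\lambda_R\quad\text{whenever }b_i\ne0.\tag{A.1}$$

For each relatively open face $Q$ of $\mathcal C$, including the interior, let $K$ be the relative interior of its normal cone. These cones partition $\mathbb R^p$. For $b\in K$ let $L=\operatorname{span}K$ and $d=\dim L$, and let $P$ be the projection onto $L$. The signed indicators of the tight sets span $L$. Hence $P$ performs signed averaging over disjoint blocks that partition the support of $b$. In particular $d\le R$ and $P_{il}=|P_{il}|\operatorname{sign}(b_ib_l)$, where $|P_{il}|\le1$ depends only on the absolute values of the entries of $b$.

Let $\mu$ be the measure on $\Gamma$ that is Lebesgue measure on each cell $K\times Q$, and let $\eta$ be the proximal map of $J$. For $\gamma>0$, the map $(b,v)\mapsto x=\gamma b+v$ is a bijection from $\Gamma$ to $\mathbb R^p$, with
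$$\eta(x)=\gamma b,\qquad dx=\gamma^d\,d\mu,\qquad\nabla\eta=P\ \text{ a.e.}\tag{A.2}$$

Put $\omega(A)=\sum_{i\in A}|x_i|-\Lambda_{|A|}$. This function is supermodular, so it has a smallest maximizer $S_E(x)$ among the sets containing $E$.

**Lemma A.1.**

(i) *$S_\emptyset$ is the support of $\eta(x)$, and $S_E\subseteq S_{E'}$ if $E\subseteq E'$. The set $S_E(\gamma b+v)$ does not depend on $\gamma$.*

(ii) *$S_E$ depends only on $(|x_l|)_{l\notin E}$. For $i\notin E$ there is a threshold $T_{E,i}\ge\lambda_{|S_{E\cup\{i\}}|}$, depending only on $(|x_l|)_{l\notin E\cup\{i\}}$, as follows. For $|x_i|>T_{E,i}$ we have $S_E=S_{E\cup\{i\}}$. On $|x_i|\le T_{E,i}$ we have $i\notin S_E$, and neither $S_E$ nor $\eta$ varies with $x_i$.*

*Proof.* Write $\omega(A)=\gamma\sum_A|b_i|+(\sum_A|v_i|-\Lambda_{|A|})$. The unconstrained maximizers are the tight supersets of the support, which identifies $S_\emptyset$. For $E\subseteq E'$, supermodularity gives $\omega(S_E\cap S_{E'})\ge\omega(S_E)$, so $S_E\subseteq S_{E'}$. On supersets of the support, changing $\gamma$ adds a constant to $\omega$. This proves (i).

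For (ii), take
$$T_{E,i}=\max_{A\supseteq E,\ i\notin A}\omega(A)-\max_{A\supseteq E\cup\{i\}}\big(\omega(A)-|x_i|\big).$$
Choosing $A=S_{E\cup\{i\}}\setminus\{i\}$ in the first maximum gives the lower bound. The claims about $S_E$ follow by comparing the two maxima. When $i\notin S_E$ we have $\eta_i=0$, so $\eta$ solves a problem that does not involve $x_i$. ∎

### A.2. A density formula

On $\Gamma$ define
$$\tau^2=\sigma^2+\|\beta-b\|^2,\qquad\rho=\langle v,\beta-b\rangle=\langle v,\beta\rangle-J(b),\qquad D=\sigma^2+\|\beta-P\beta\|^2.$$
With $Z\sim\mathcal N(0,1)$ and the convention $s_+^0=1\{s>0\}$, put
$$\psi_N(t)=\frac{\mathbb E(t+\sigma Z)_+^N}{N!},\qquad c_n=2^{(n+1)/2}\,\Gamma\Big(\frac{n+1}2\Big).$$

**Lemma A.2.** *On $\{d<n\}$, the law of $(\hat b,\hat v)$ has $\mu$-density $c_nD\,\phi(v)\,\tau^{-n-1}\psi_{n-1-d}(\rho)$.*

*Proof.* Fix a cell with $d<n$. The vector $\ell=Pv$ is constant on $Q$, and $J(b)=\langle\ell,b\rangle$ on $\bar K$. Almost surely $X$ is injective on $L$ and $y\notin XL$. So $\|y-Xb\|+\langle\ell,b\rangle$ is smooth and strictly convex on $L$. Let $b$ be its stationary point, if there is one, $u$ the normalized residual, and $v=X'u$. A point of $K$ solves our program exactly when it is this stationary point and $v\in\bar Q$. We compute the density of $(b,v)$ on $L\times(\ell+L^\perp)$.

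Let $\mathbf G=[z/\sigma,X]$ and regard $L$ as a subspace of $\mathbb R^{p+1}$. Put $e=(\sigma,\beta-P\beta)/\sqrt D$, $\theta=(P\beta-b)/\sqrt D$ and $t=\langle\mathbf Ge,u\rangle$. The residual is $\sqrt D\,\mathbf G(\theta+e)$. In orthonormal coordinates, the Gram matrix $\Omega$ of $\mathbf G$ on $L\oplus\mathbb Re$ is Wishart of dimension $d+1$ with $n$ degrees of freedom. Stationarity says that $\Omega\binom\theta1=\varrho\binom\ell t$, where $\varrho=t+\langle\ell,\theta\rangle>0$. Equivalently,
$$\Omega=\begin{pmatrix}\Xi+\ell\ell'&t\ell-\Xi\theta\\(t\ell-\Xi\theta)'&t^2+\theta'\Xi\theta\end{pmatrix},\qquad\Xi\succ0.$$
The map $(\Xi,\theta,t)\mapsto\Omega$ is injective on $\{\varrho>0\}$ and has Jacobian $2\varrho\det\Xi$. Moreover,
$$\det\Omega=\varrho^2\det\Xi,\qquad\operatorname{tr}\Omega=\|\ell\|^2+t^2+\operatorname{tr}\big(\Xi(I+\theta\theta')\big).$$

The Wishart density is $(\det\Omega)^{(n-d-2)/2}e^{-\operatorname{tr}\Omega/2}/Z_{d+1}(n)$, where $Z_k(n)=2^{nk/2}\pi^{k(k-1)/4}\prod_{i=0}^{k-1}\Gamma(\frac{n-i}2)$. The integral over $\Xi$ is a Wishart integral with $n+1$ degrees of freedom. Therefore $(\theta,t)$ has density
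$$\frac{2Z_d(n+1)}{Z_{d+1}(n)}\,\frac{\varrho_+^{n-1-d}e^{-(\|\ell\|^2+t^2)/2}}{(1+\|\theta\|^2)^{(n+1)/2}}=\frac{c_n\,\phi(\ell)\phi(t)\,\varrho_+^{n-1-d}}{(n-1-d)!\,(1+\|\theta\|^2)^{(n+1)/2}},$$
by the duplication formula.

The component of $\mathbf G'u=(v_0,v)$ orthogonal to $L\oplus\mathbb Re$ is an independent standard normal vector. Substitute $db=D^{d/2}d\theta$, $\sqrt D\varrho=\rho+\sigma v_0$ and $\tau^2=D(1+\|\theta\|^2)$, and integrate over $v_0$. This gives the stated density.

In particular, $v$ almost surely avoids the relative boundary of $Q$. If $(b,v)\in K\times Q$, every solution has $v$ as a subgradient and so lies in $\bar K$. By strict convexity it equals $b$. ∎

## Appendix B. Deleting one variable

Fix $j$ with $\beta_j\le0$. The *reduced model* omits column $j$, uses the weights $\lambda_1,\dots,\lambda_{p-1}$, and has noise variance $\sigma^2+\beta_j^2$. We mark its objects with an index $0$.

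Write $\tilde R=|S_{\{j\}}|$ and $T=T_{\emptyset,j}$. Both depend only on $x_{-j}=\gamma b^0+v^0$. By Lemma A.1, $\tilde R$ is a function of $(b^0,v^0)$ alone, and
$$T=\max\{t:(v^0,t)\in\mathcal C\}\ge\lambda_{\tilde R}.$$
The equality holds because $\eta_j=0$ exactly when $(v^0,x_j)\in\mathcal C$. Inside the expectation $\mathbb E$, we evaluate $\tilde R$ and $T$ at the solution of the reduced regression.

**Proposition B.1.** *Let $1\le r\le\min(p,n-3)$.*

(a) $\mathbb E[\lambda_R;\ \hat b_j>0,\ R\le r]\le\mathbb E[\phi(T);\ \tilde R\le r]$.

(b) *If $\beta_j=0$, then*
$$\mathbb P(\hat b_j>0,\ R\le r)\le\mathbb E[\bar\Phi(T);\ \tilde R\le r]+\frac{3\phi(\lambda_r)}{\lambda_r^3\sqrt{n-r-1}}.$$

The rest of this appendix proves the proposition. Write $\lambda=\lambda_r$.

### B.1. Two identities

A *term* is an expression $a\gamma^le^{-\gamma c}$ in a variable $\gamma$. Here $l\ge-1$ is an integer, $a$ and $c\ge0$ are functions on $\Gamma$, and $a=0$ where $d+l\ge n$. Define
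$$[a\gamma^le^{-\gamma c}]_n=c_n\int a\,\phi(v)\,\tau^{-n-1}\,\psi_{n-1-d-l}(\rho-c)\,d\mu,$$
and extend this linearly to sums and integrals of terms. We usually omit the subscript. By Lemma A.2, $[aD]=\mathbb E\,a(\hat b,\hat v)$.

On $\Gamma$ define
$$1_+=1\{b_j>0\},\qquad H=1\{\tilde R\le r\},\qquad I_i=1\{|S_{\{j\}}|\le r<|S_{\{i,j\}}|\},$$
$$M=\sum_{i\ne j}I_i\,\beta_i(\gamma\beta_i-v_i),\qquad g=v_j+\gamma(b_j-\beta_j),\qquad G=\gamma b_j^++(v_j-\lambda)_+.$$
If $I_i=1$, then $H=1$ and $b_i=0$. If $H=1$, then $d\le r$. If $b_j>0$, then $\tilde R$ is the size of the support, so $v_j\ge\lambda$ on $\{1_+H=1\}$ by (A.1). Consequently $G=(x_j-\lambda)_+$ on $\{H=1\}$.

For a function $w$ put $w^*(t)=tw(t)-w'(t)$, so that $(\phi w)'=-\phi w^*$. We use $w_0=1$ and, only when $\beta_j=0$,
$$w_1(t)=\frac{t-\lambda+\lambda^{-1}}{\lambda},\qquad w_2(t)=\frac{\bar\Phi(t)}{\phi(t)}=\int_0^\infty e^{-\xi t-\xi^2/2}\,d\xi.$$
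Note that $w_2^*=1$. Finally, let $B_n=[HDG]_n$.

**Lemma B.2.** *For these choices of $w$,*
$$[1_+HD\,w^*(g)]\le\mathbb E[\phi(T)w(T);\ \tilde R\le r]+[1_+w(g)\,(b_j-(P\beta)_j)\,M].\tag{B.1}$$
*If $\beta_j=0$, then also*
$$[\gamma^{-1}GM]=B_n-B_{n+2}.\tag{B.2}$$

*Proof.* We first derive identities in the normal means model, and then transfer them.

*Step 1: differentiating in the signal strength.* Let $\mathbb E_\gamma$ denote expectation under $x\sim\mathcal N(\gamma\beta,I)$. Let $U(\gamma,x)$ be locally Lipschitz, of polynomial growth together with its derivatives, and zero for large $\gamma$. Suppose that $\partial_iU=0$ a.e. on $\{I_i=1\}$ for every $i\ne j$. Put $\dot U=\partial_\gamma U+\langle\beta,\nabla U\rangle$.

The function $H-I_i=1\{|S_{\{i,j\}}|\le r\}$ does not depend on $x_i$. Gaussian integration by parts therefore gives
$$\mathbb E_\gamma[HU(x_i-\gamma\beta_i)]=\mathbb E_\gamma[H\partial_iU]+\mathbb E_\gamma[I_iU(x_i-\gamma\beta_i)].$$
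For $i=j$ this holds without the last term. Multiply by $\beta_i$, sum over $i$, and use $x_i=v_i$ on $\{I_i=1\}$. We obtain $\frac d{d\gamma}\mathbb E_\gamma[HU]=\mathbb E_\gamma[H\dot U-UM]$, an analogue of Russo's formula for pivotal coordinates. Hence
$$\int_0^\infty\mathbb E_\gamma[H\dot U]\,d\gamma=\int_0^\infty\mathbb E_\gamma[UM]\,d\gamma-\mathbb E_0[HU].\tag{B.3}$$

*Step 2: changing variables.* Let $\chi=(\gamma^2\sigma^2+\|\gamma\beta-\eta(x)\|^2)^{1/2}=\gamma\tau$. By (A.2), almost everywhere,
$$\dot\chi=D/\tau,\qquad\partial_j\chi=(b_j-(P\beta)_j)/\tau.$$
For $\kappa\in C_c^\infty(0,\infty)$ put
$$F(s)=\int_0^\infty t^{-1}\kappa(t)\,e^{ts-t^2/2}\,dt,\qquad\langle A\rangle=\int_0^\infty\mathbb E_\gamma[A\,\kappa(\chi)/\tau]\,d\gamma.$$
We have $\phi(x-\gamma\beta)=\phi(v)e^{-\chi^2/2}\,\mathbb Ee^{\gamma(\rho+\sigma Z)}$. So (A.2) gives
$$\langle a\gamma^le^{-\gamma c}\rangle=\int a\,\phi(v)\,\tau^{-d-l-2}\ \mathbb EF^{(d+l+1)}\Big(\frac{\rho-c+\sigma Z}\tau\Big)\,d\mu.\tag{B.4}$$
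If $F$ is replaced by $F_n(s)=c_ns_+^n/n!$, the right side becomes $[a\gamma^le^{-\gamma c}]_n$.

*Step 3: two choices of $U$.* Let $\chi^0$ be $\chi$ evaluated with $x_j=0$, and take
$$U=1\{x_j>0\}\,w^*(g)\int_{\chi^0}^{\chi}\kappa(t)\,dt.$$
Here $g=x_j-\gamma\beta_j$, so $\dot g=0$. The integral vanishes for $|x_j|\le T$, and also for large $\gamma$ because $\chi,\chi^0\ge\gamma\sigma$. By Lemma A.1, $U$ is admissible. In (B.3), integrate out $x_j$ in the part containing $\dot\chi^0$, and integrate by parts in $x_j$ on the right side. This gives
$$\langle1_+HDw^*(g)\rangle=\mathcal R+\langle1_+w(g)(b_j-(P\beta)_j)M\rangle-\mathbb E_0\Big[Hw(x_j)\,\eta_j^+\,\frac{\kappa(\|\eta\|)}{\|\eta\|}\Big],\tag{B.5}$$
where, by the same change of variables in $p-1$ dimensions,
$$\begin{aligned}\mathcal R&=\int_0^\infty\mathbb E_\gamma\big[H\,(\phi w)(T-\gamma\beta_j)\,\kappa(\chi^0)D_0/\tau_0\big]\,d\gamma\\&=\int H\phi(T)w(T)\,D_0\,\phi(v^0)\,\tau_0^{-d_0-2}\ \mathbb EF^{(d_0+1)}\Big(\frac{\rho_0+\beta_jT+\sigma Z}{\tau_0}\Big)\,d\mu^0.\end{aligned}$$

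For $\beta_j=0$, take also $U=(x_j-\lambda)_+\,\kappa(\chi)/\chi$. Then (B.3) reads
$$\langle HDG\rangle^\sharp=\langle\gamma^{-1}GM\rangle-\mathbb E_0\Big[H(x_j-\lambda)_+\frac{\kappa(\|\eta\|)}{\|\eta\|}\Big].\tag{B.6}$$
The mark $\sharp$ means that $\kappa(t)$ is replaced by $(\kappa(t)/t)'$. After an integration by parts, this replaces $F'$ by $F'-sF$ in (B.4).

*Step 4: replacing $F$ by $F_n$.* Each of (B.5) and (B.6) can be written as
$$\sum_{e=0}^n\int F^{(e)}\,d\nu_e=0,\tag{B.7}$$
with signed measures $\nu_e$ that do not depend on $\kappa$. The order is at most $n$ because $d\le n-3$ and $l\le2$. We check that these measures have all exponential moments and no atom at zero.

In every use of (B.4), $|a|=O(\tau^{l+1})$. The function $\tau^{-d-1}$ is integrable on a $d$-dimensional cone, $v$ and $\rho/\tau$ are bounded, and $\tau\ge\sigma$. A nonzero shift occurs only for $w_2$. There $c=\xi b_j\le\xi\tau$, and $\xi$ has Gaussian weight. The variable $Z$ makes these measures absolutely continuous. The same reasoning applies to $\mathcal R$.

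In the $\mathbb E_0$ terms write $x=t\theta+v$ with $(\theta,v)\in\Gamma$ and $\|\theta\|=1$. Then $\phi(x)=\phi(v)e^{-tJ(\theta)-t^2/2}$, the radial volume element is $t^{d-1}dt$ with $d\ge1$, and $H$ does not depend on $t$. Integrating over $t$ gives derivatives of $F$ at $-J(\theta)$, or at $-J(\theta)-\xi\theta_j^+$ for $w_2$. These measures have Gaussian tails and are supported in $(-\infty,-\lambda_p]$.

Since $\kappa$ is arbitrary, (B.7) holds for $F(s)=e^{ts}$ with $t>0$. By analyticity it holds for all complex $t$. Fourier inversion gives it for $F\in C_c^\infty(\mathbb R)$. Truncation, mollification and dominated convergence then give it for $F=F_n$.

For $F=F_n$ the $\mathbb E_0$ terms vanish. Since $c_{n+2}=(n+1)c_n$, we have $sF_n=F_{n+2}'$, and (B.6) becomes (B.2). In $\mathcal R$ the function $F_n^{(d_0+1)}$ is nondecreasing and convex. Replacing $\beta_jT+\sigma Z$ by $(\sigma^2+\beta_j^2)^{1/2}Z$ can therefore only increase $\mathcal R$. By Lemma A.2 for the reduced model, the result is $\mathbb E[\phi(T)w(T);\tilde R\le r]$. This proves (B.1). ∎

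### B.2. The sign of the correction

Call a term *positive* if $l\le1$ and $a,c$ are nonnegative functions of $|b_1|,\dots,|b_p|,b_j,v_j$ only. Such terms will always be multiplied by $H$ or $M$, which restricts them to $d\le r$.

**Lemma B.3.** *Let $A$ be a sum or integral of positive terms. Then:*

(i) $0\le[AM]\le[\gamma AHD]$, *and increasing a shift $c$ cannot increase $[AM]$;*

(ii) $[\beta_k\operatorname{sign}(b_k)\,AM]\ge0$ *for $k\ne j$.*

*Proof.* Consider one term and let $N=n-1-d-l\ge1$. The function $\psi_N$ is nondecreasing and convex, with $\psi_N'=\psi_{N-1}$. We have
$$[AM]=c_n\sum_{i\ne j}\int I_i\,a\,\phi(v)\,\tau^{-n-1}\big\{\beta_i^2\psi_N'(\rho-c)-\beta_iv_i\psi_N(\rho-c)\big\}\,d\mu.$$
Use the coordinates $x=b+v$, in which $d\mu=dx$, and integrate over $x_i$ first. By Lemma A.1, the set where $I_i=1$ is empty or an interval $[-t,t]$. On it $v_i=x_i$, while $b$ and $v_{-i}$ stay fixed. Write $\rho=\rho_i+\beta_iv_i$.

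The integral of $\beta_iv_i\phi(v_i)\psi_N(\rho-c)$ over $[-t,t]$ is nonnegative. Also $\sum_iI_i\beta_i^2\le HD$. This gives the upper bound in (i).

The integral of $\phi(v_i)$ times the expression in braces equals
$$|\beta_i|\,\phi(t)\,\big\{\psi_N(\rho_i-c+|\beta_i|t)-\psi_N(\rho_i-c-|\beta_i|t)\big\}.$$
This is nonnegative and, by convexity, nondecreasing in $\rho_i-c$. That proves the rest of (i).

In (ii), the summand $i=k$ vanishes. For $i\ne k$, pair $x$ with its reflection in coordinate $k$. The reflection changes the signs of $b_k$ and $v_k$, and preserves $a,c,d,t,I_i$ and $\phi(v)$. The member of the pair with $\beta_kb_k>0$ has the larger $\rho_i$ and the smaller $\tau$, so it carries the larger weight. ∎

For $b_j>0$ we have
$$(P\beta)_j\ge\beta_j+\sum_{k\ne j}|P_{jk}|\,\beta_k\operatorname{sign}(b_k).$$
On $\{1_+H=1\}$, each $w(g)$ is a sum or integral of positive terms, because $v_j\ge\lambda$. So (B.1) and Lemma B.3 give
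$$[1_+HDw^*(g)]-\mathbb E[\phi(T)w(T);\tilde R\le r]\ \le\ [1_+w(g)(b_j-\beta_j)M]\ \le\ [1_+HD\,\gamma(b_j-\beta_j)w(g)].\tag{B.8}$$

### B.3. Proof of Proposition B.1

Take $w=w_0$ in (B.8). Then $w^*(g)-\gamma(b_j-\beta_j)w(g)=v_j$, so
$$\mathbb E[\hat v_j;\ \hat b_j>0,\ R\le r]=[1_+HDv_j]\le\mathbb E[\phi(T);\ \tilde R\le r].$$
Together with (A.1), this proves (a).

Now let $\beta_j=0$. By Lemma B.3(i) and $v_j\ge\lambda$,
$$[1_+w_2(g)b_jM]\le\lambda^{-1}[b_j^+M]\le\lambda^{-1}[\gamma^{-1}GM].$$
The first inequality of (B.8) and the identity (B.2) now give
$$\mathbb P(\hat b_j>0,\ R\le r)\le\mathbb E[\bar\Phi(T);\ \tilde R\le r]+\lambda^{-1}(B_n-B_{n+2}).\tag{B.9}$$
It remains to bound the difference.

*A bound on $B_n$.* We have $w_1^*(t)=(t-\lambda)(1+w_1(t))$. On $\{1_+H=1\}$ it follows that
$$w_1^*(g)-\gamma b_jw_1(g)=G+(v_j-\lambda)w_1(g).$$
The last summand has nonnegative coefficients, so (B.8) gives
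$$[1_+HDG]\le\mathbb E[\phi(T)w_1(T);\ \tilde R\le r].$$
On $\{b_j<0\}$ we have $G=0$. On $\{b_j=0\}$, the density of Lemma A.2 is the reduced density times $\phi(v_j)1\{|v_j|\le T\}$. This part of $B_n$ therefore equals $\mathbb E[\int_\lambda^T(t-\lambda)\phi(t)\,dt;\ \tilde R\le r]$. Since $w_1^*(t)\ge t-\lambda$ for $t\ge\lambda$, the inner integral is at most $\phi(\lambda)w_1(\lambda)-\phi(T)w_1(T)$. Adding the two parts,
$$0\le B_n\le\bar B:=\phi(\lambda)/\lambda^2.$$
This holds for every sample size $n\ge r+3$, with the weights, $\beta$ and $\sigma$ held fixed.

*A bound on the difference.* Let $N=n-r-1$. For $N\le9$, we have $B_n-B_{n+2}\le\bar B\le3\bar B/\sqrt N$. Suppose $N\ge10$.

By the form of (B.4), $B_n=\int f_n\,d\pi$, where $f_n(e,s)=c_ns^{n-1-e}/(n-1-e)!$. Here $\pi$ is a positive measure on $\{0\le e\le r+1,\ s>0\}$ that does not depend on $n$. Put
$$Y_n=\frac{f_{n+2}}{f_n}=\frac{(n+1)s^2}{(n+1-e)(n-e)}.$$
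Let $k\ge1$ be the largest integer with $k(k+1)\le N/4$. Then $n-2k\ge r+3$ and $N<6(k+1)^2$. Since $n-e\ge N$, we have $Y_{n-2i}\le Y_n(1-2i/N)^{-2}$ for $i\le k$. Hence
$$\frac{f_{n-2k}}{f_n}\ge Y_n^{-k}\Big(1-\frac{k(k+1)}N\Big)^2\ge\frac9{16}\,Y_n^{-k}.$$
Using $(1-Y)Y^k\le1/(2(k+1))$ for $Y>0$, we obtain
$$B_n-B_{n+2}=\int(1-Y_n)f_n\,d\pi\le\frac{8B_{n-2k}}{9(k+1)}\le\frac{3\bar B}{\sqrt N}.$$
Inserting this in (B.9) proves (b). ∎

## Appendix C. Proofs of Theorems 1.2 and 2.1

We also need bounds with no restriction on $R$. If $\beta_j=0$, then
$$\mathbb E[\lambda_R;\ \hat b_j>0]\le\mathbb E\phi(T),\qquad\mathbb P(\hat b_j>0)\le\mathbb E\bar\Phi(T).\tag{C.1}$$
To see this, let $u^0$ be the reduced dual solution, $v^0=X_{-j}'u^0$ and $\zeta=X_j'u^0$. Comparing optimal values gives
$$\langle y,u^0\rangle\ge\|y-X\hat b\|+J(\hat b)\ge\langle y-X\hat b,u^0\rangle+J(\hat b).$$
Thus $\zeta\hat b_j\ge J(\hat b)-\langle v^0,\hat b_{-j}\rangle$. Suppose $\hat b_j>0$. The right side is at least $T\hat b_j$, because $(v^0,T)\in\mathcal C$. It is also at least $J(\hat b)-J(\hat b_{-j},0)\ge\lambda_R\hat b_j$. Hence $\zeta\ge\max(T,\lambda_R)$. Given $(y,X_{-j})$, the variable $\zeta$ is centered normal with variance at most one, and (C.1) follows.

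**Proof of Theorem 1.2.** The function $h(i)=1/\phi(\lambda_i)$ is nonincreasing and is constant for $i\ge m$. So
$$h(i)=h(m)+\sum_{r<m}\big(h(r)-h(r+1)\big)1\{i\le r\},\tag{C.2}$$
with nonnegative coefficients. For a null $j$, (1.3), Proposition B.1(a), (C.1) and $T\ge\lambda_{\tilde R}$ give
$$\frac{2p}q\,\mathbb E\Big[\frac1R;\ \hat b_j>0\Big]\le\mathbb E\Big[\frac{\lambda_R}{\phi(\lambda_R)};\ \hat b_j>0\Big]\le\mathbb E\,\frac{\phi(T)}{\phi(\lambda_{\tilde R})}\le1.$$
Reversing the sign of column $j$ gives the same bound for $\hat b_j<0$. Summing over both signs and all nulls proves the FDR bound.

The function $h(i)1\{i\le n-3\}$ is a nonnegative combination of the indicators $1\{i\le r\}$ with $r\le\min(p,n-3)$. So Proposition B.1(a) alone gives $\mathbb E[1/R;\ \hat b_j>0,\ R\le n-3]\le q/(2p)$ whenever $\beta_j\le0$, and symmetrically for $\beta_j\ge0$. Each null has two wrong signs and each nonnull has one, for a total of $p+p_0$. ∎

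**Proof of Theorem 2.1.** Apply (C.2) to $h(i)=1/(i\wedge m)$. For a null $j$, Proposition B.1(b) and (C.1) give
$$\mathbb E\Big[\frac1R;\ \hat b_j>0\Big]\le\mathbb E\,\frac{\bar\Phi(\lambda_{\tilde R})}{\tilde R\wedge m}+\sum_{r<m}\frac{3\phi(\lambda_r)}{r(r+1)\lambda_r^3\sqrt{n-r-1}}\le\frac q{2p}(1+\varepsilon),$$
where the last step uses (1.4). Sum over signs and nulls.

If $q\le1/2$, then $\lambda_r^2\ge c\log(em/r)$ for an absolute $c>0$. The terms of $\varepsilon$ with $r\le n/2$ sum to at most $Cn^{-1/2}\sum_{r<m}[r\log(em/r)]^{-1}=O(n^{-1/2}\log\log n)$. The remaining terms sum to $O(n^{-1/2})$. ∎

## Appendix D. The negative results

### D.1. Proof of Proposition 1.1

Draw the support $S$ of $\beta$ uniformly among sets of size $k=\lfloor\sqrt p\rfloor$, with independent $\mathcal N(0,t^2)$ coefficients. Given $(X,S)$, the response is $\mathcal N(0,t^2X_SX_S'+\sigma^2I)$, and $X_SX_S'=(k/n)(I+o_P(1))$. So, uniformly in $t$, the law of $(X,S,y)$ is within $o(1)$ in total variation of a law under which $y\sim\mathcal N(0,(t^2k/n+\sigma^2)I)$ is independent of $(X,S)$. Under that law the FDR is $(1-k/p)\,\mathbb P(R>0)$. Since $R=0$ requires $X'y\in\sigma\mathcal C$, we have $\mathbb P(R>0)\to1$ as $t\to\infty$. ∎

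### D.2. Proof of Theorem 2.2

For a large integer $k$ take
$$p=k^3,\qquad q=k^{-10},\qquad\alpha=q/p,\qquad s_l=\sum_{i\le l}\lambda_{\rm BH}(i)^2,\qquad n=k-1+\lceil s_k\rceil.$$
Then $n\asymp k\log k$. All weights are of order $\sqrt{\log k}$ and at least $\lambda_*=\bar\Phi^{-1}(q/2)$. The two weight sequences agree for $i\le2k+1$. In this range $\lambda_i^2-\lambda_{i+1}^2\le2/i$, because $e^{t^2/2}\bar\Phi(t)$ decreases.

Let $\beta_i=\delta^i$ for $i\le2k$ and $\beta_i=0$ otherwise, and let $\sigma=\delta^{2k+1}$. We send $\delta\to0$ with $X$ and $z/\sigma$ fixed. Fix a null $j$.

*Limiting dual solutions.* For $0\le l<2k$ define the decreasing families
$$E_l=\{u:\|u\|\le1,\ X_i'u=\lambda_i\text{ for }i\le l\},\qquad E_l^*=\{u\in E_l:|X_j'u|\le\lambda_{l+1}\}.$$
Let $u_l$ and $u_l^*$ be their points of least norm, or zero if the set is empty. Let $L$ and $L^*\le L$ be the last indices at which the respective sets are nonempty. We will use the standard fact that the least squared norm of a solution of $X_i'u=a_i$, $i\le l$, is distributed as $\|a\|^2/\chi^2_{n-l+1}$.

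Let $u^\circ$ be the unit vector maximizing $X_{L+1}'u$ over $E_L$. Let $u^\bullet$ maximize $X_{L^*+1}'u$ over
$$\{u\in E^*_{L^*}:\ |X_{L^*+1}'u|+|X_j'u|\le\lambda_{L^*+1}+\lambda_{L^*+2}\},\tag{D.1}$$
with $u^\bullet=0$ if there is no unique maximizer.

The event $\mathcal E=\{|X_j'u^\circ|>\lambda_{L+1}\}$ has probability $\alpha(L+1)\le q$ given $X_{-j}$. It holds automatically when $L^*<L$. Hence $\mathcal E\cap\{L^*=l\}$ is determined by $X_1,\dots,X_{l+1},X_j$.

Let $\mathcal B$ be the union of the following events.

1. $|L-k|>k^{0.6}$, or $\|X_j\|>2\sqrt n$, or $X_k$ is within distance $\sqrt{n/2}$ of the span of $X_1,\dots,X_{k-1}$. By chi-square concentration this has probability $O(e^{-k^{0.1}})$.
2. $|X_{l+1}'u_l|\ge\lambda_*$ for some $l$, or $|X_i'u^\circ|\ge\lambda_*$ for some $i>L+1$ other than $j$. This does not involve $X_j$, so its intersection with $\mathcal E$ has probability at most $2pq^2$.
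3. $u_l^*\ne u_l$ and $|X_{l+1}'u_l^*|\ge\lambda_*$ for some $l$. The first condition forces $|X_j'u_l|>\lambda_*$, so the probability is at most $2kq^2$.
4. $|X_i'u^\bullet|\ge\lambda_*$ for some $i>L^*+1$ other than $j$. By the measurability just noted, its intersection with $\mathcal E$ has probability at most $pq^2$.

Thus $\mathbb P(\mathcal E\cap\mathcal B)=O(\alpha k^{-4})$.

Work on $\mathcal E\setminus\mathcal B$. The convex set (D.1) contains $u^*_{L^*}$. It has no point with $X_{L^*+1}'u=\lambda_{L^*+1}$, since such a point would lie in $E^*_{L^*+1}$. So the maximum lies in $(-\lambda_*,\lambda_{L^*+1})$. A maximizer of norm less than one could be improved by moving towards a solution of $X_i'u=\lambda_i$ $(i\le L^*+1)$, $X_j'u=0$. All maximizers therefore have norm one, and the maximizer is unique. By item 4, $u^\bullet$ is dual feasible. Similarly, $u^\circ$ is feasible for the reduced dual.

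For any dual feasible $u$, summation by parts gives
$$\langle y,u^\bullet-u\rangle=\sum_{l\le L^*}a_l\Big(\Lambda_l-\sum_{i\le l}X_i'u\Big)+\delta^{L^*+1}X_{L^*+1}'(u^\bullet-u)+O(\delta^{L^*+2}),$$
where $a_l\ge\delta^{L^*}/2$ for small $\delta$ and each parenthesis in the sum is nonnegative. At $u=\hat u$ the left side is at most zero. So every limit point of $\hat u$ lies in $E_{L^*}$, hence in (D.1), and is a maximizer there. Thus $\hat u\to u^\bullet$. In the same way, all reduced dual solutions tend to $u^\circ$.

If $\hat b_j=0$, then $\hat u$ also solves the reduced dual. But $u^\bullet\ne u^\circ$, since $u^\circ$ is infeasible for the full dual on $\mathcal E$. So $j$ is selected for all small $\delta$. By (A.1), for small $\delta$,
$$R\le L^*+2,\quad\text{with equality only if }X_{L^*+1}'u^\bullet\ge\lambda_{L^*+2}.\tag{D.2}$$
In particular $R\le L+1+1_{\mathcal W}$, where $\mathcal W=\{X_{L+1}'u^\circ\ge\lambda_{L+2}\}$.

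*The baseline contribution.* Let $|l-k|\le k^{0.6}$. Unless $|X_{l+1}'u_l|\ge\lambda_*$, each of the disjoint events $\mathcal W\cap\{L=l\}$ and $\{L>l\}$ implies that $E_l$ has a point with $X_{l+1}'u=\lambda_{l+2}$. Hence
$$\mathbb P(\mathcal W,\ L=l)\le\mathbb P\big(s_l+\lambda_{l+2}^2\le\chi^2_{n-l}<s_l+\lambda_{l+1}^2\big)+q=O(k^{-1}n^{-1/2}).$$
Consequently
$$\mathbb E\,\frac{1_{\mathcal E}}{L+1+1_{\mathcal W}}=\alpha\Big(1-\mathbb E\,\frac{1_{\mathcal W}}{L+2}\Big)=\alpha\big(1-O(k^{-1.4}n^{-1/2})\big).\tag{D.3}$$

*The excess contribution.* Let $\mathcal G\subseteq\mathcal E$ be the event
$$L\ge k,\qquad\|u_k\|^2\ge1-\frac1{n\lambda_k^2},\qquad|X_j'u^\circ|>\lambda_k+\frac6{\lambda_k}.$$
The first two conditions place a $\chi^2_{n-k+1}$ variable in an interval of length of order $1/\log k$ next to its mean. The third has conditional probability of order $\alpha k$. So $\mathbb P(\mathcal G)\ge c\,\alpha k/(\sqrt n\log k)$.

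We claim that $R\le k$ on $\mathcal G\setminus\mathcal B$ for small $\delta$. Otherwise (D.2) gives $u^\bullet\in E^*_{k-1}$ and $\lambda_{k+1}\le X_k'u^\bullet\le\lambda_k$. Expand $u_k$ in $X_1,\dots,X_k$. The coefficient of $X_k$ is $\lambda_k-X_k'u_{k-1}$ divided by the squared distance in item 1, so it is at most $4\lambda_k/n$ in absolute value. For large $k$,
$$\|u^\bullet-u_k\|^2\le1-\|u_k\|^2+\frac{8\lambda_k(\lambda_k-\lambda_{k+1})}n\le\frac1{n\lambda_k^2}+\frac{16}{nk}\le\frac4{n\lambda_k^2}.$$
Also $\|u^\circ-u_k\|^2\le1/(n\lambda_k^2)$. Since $\|X_j\|\le2\sqrt n$ and $|X_j'u^\bullet|\le\lambda_k$, we get $|X_j'u^\circ|\le\lambda_k+6/\lambda_k$. This contradicts the definition of $\mathcal G$.

On $\mathcal G\setminus\mathcal B$, therefore, $1/R$ exceeds the integrand of (D.3) by at least $1/(k(k+1))$. Apply Fatou's lemma and sum over the $p-2k$ nulls:
$$\liminf_{\delta\to0}\mathrm{FDR}\ \ge\ q\Big(1-\frac2{k^2}\Big)\Big(1+\frac{c'}{k\sqrt n\log k}-O\big(k^{-1.4}n^{-1/2}\big)\Big).$$
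As $n\asymp k\log k$, the right side exceeds $q$ for large $k$. ∎

## References

Bogdan, M., van den Berg, E., Sabatti, C., Su, W. and Candès, E. J. (2015). SLOPE—adaptive variable selection via convex optimization. *Ann. Appl. Stat.* **9** 1103–1140.

Bogdan, M., van den Berg, E., Su, W. and Candès, E. J. (2013). Statistical estimation and testing via the sorted $\ell_1$ norm. arXiv:1310.1969.

Bu, Z., Klusowski, J., Rush, C. and Su, W. (2021). Characterizing the SLOPE trade-off: A variational perspective and the Donoho–Tanner limit. arXiv:2105.13302.

Candès, E., Fan, Y., Janson, L. and Lv, J. (2018). Panning for gold: "Model-X" knockoffs for high dimensional controlled variable selection. *J. R. Stat. Soc. Ser. B* **80** 551–577.

Derumigny, A. (2018). Improved bounds for square-root Lasso and square-root Slope. arXiv:1703.02907.

Hejný, I., Wallin, J. and Bogdan, M. (2023). Weak pattern convergence for SLOPE and its robust versions. arXiv:2303.10970.

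Hu, H. and Lu, Y. M. (2019). SLOPE for sparse linear regression: Asymptotics and optimal regularization. arXiv:1903.11582.

Kos, M. and Bogdan, M. (2020). On the asymptotic properties of SLOPE. arXiv:1908.08791.

Stucky, B. and van de Geer, S. (2017). Sharp oracle inequalities for square root regularization. arXiv:1509.04093.

Su, W. and Candès, E. (2016). SLOPE is adaptive to unknown sparsity and asymptotically minimax. *Ann. Statist.* **44** 1038–1068.

Thrampoulidis, C., Oymak, S. and Hassibi, B. (2015). Regularized linear regression: A precise analysis of the estimation error. In *Proc. 28th Conference on Learning Theory*.

Tian Harris, X., Panigrahi, S., Markovic, J., Bi, N. and Taylor, J. (2016). Selective sampling after solving a convex problem. arXiv:1609.05609.

Zhou, Q. (2014). Monte Carlo simulation for Lasso-type problems by estimator augmentation. *J. Amer. Statist. Assoc.* **109** 1495–1516.
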